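\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{subsection}

\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\fZ}{\mathfrak{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\nN}{\mathcal{N}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\dD}{\mathcal{D}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\mM}{\mathcal{M}}
\newcommand{\pP}{\mathcal{P}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\DT}{\mathcal{DT}}
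\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hall}{Hall}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Ss}{SS}
\DeclareMathOperator{\Grad}{Grad}
\DeclareMathOperator{\Filt}{Filt}
\DeclareMathOperator{\mx}{max}

\title[Rationality of categorical PT theory]{Rationality of categorical Pandharipande-Thomas theory for local surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the generating series of Pandharipande-Thomas categories of a local surface is rational and invariant under $q\leftrightarrow 1/q$, for every smooth projective surface and every curve class. Toda proved this for irreducible classes. More precisely, the PT categories of a fixed class are built from finitely many semiorthogonal components, and the multiplicities of each component form a rational function with this symmetry. We also extend the theory to D0-D2-D6 bound states of any rank, framed by an arbitrary vector bundle. The proof goes through a categorical wall-crossing formula at every wall. Its tool is a weight attached to each graded point of the singular support, and it uses no good moduli spaces.
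\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
\subsubsection{Background}
Let $S$ be a smooth projective surface and $X=\mathrm{Tot}_S(\omega_S)$. For $(\beta,n)\in\NS(S)\oplus\bZ$, let $P_n(X,\beta)$ be the moduli space of Pandharipande-Thomas (PT) stable pairs~\cite{PT09}. The series of numerical PT invariants of a Calabi-Yau 3-fold in a fixed curve class is a rational function invariant under $q\leftrightarrow 1/q$. This follows from the wall-crossing formula~\cite{Tod10,Bri11}
\begin{align}\label{eq:numerical}
\sum_{n,\beta}P_{n,\beta}q^ny^\beta=\prod_{n>0,\,\beta>0}\exp\bigl((-1)^{n-1}nN_{n,\beta}q^ny^\beta\bigr)\sum_{n,\beta}L_{n,\beta}q^ny^\beta .
\end{align}

Toda~\cite{Toda} constructed $\mathbb{C}^*$-equivariant DT categories $\DT(P_n(X,\beta))$ as singular support quotients. For \emph{irreducible} $\beta$ and $n\ge0$, he decomposed $\DT(P_n(X,\beta))$ into $\DT(P_{-n}(X,\beta))$ and $n$ DT categories of one dimensional stable sheaves. He deduced the rationality and the symmetry of the series of PT categories in a Grothendieck group~\cite[Theorem~1.4.1, Corollary~1.4.2]{Toda}. For general $\beta$ he conjectured that the walls in (\ref{eq:numerical}) give fully-faithful functors, and that the wall at slope zero gives an equivalence~\cite[Conjectures~4.2.14, 4.2.15]{Toda}.

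\subsubsection{Reducible curve classes}
The fully-faithful functors were constructed for reduced classes at walls of large slope, together with their complements at simple walls~\cite[Theorems~1.4.7, 1.4.8]{Toda}. They were also constructed at certain walls attached to $(-1)$-curves~\cite{Todb}. Complete decompositions are known for the resolved conifold~\cite{Todc}, and for the MNOP/PT wall in reduced classes~\cite{PaTo}.

For a general class two difficulties arise. Strictly semistable objects may have large non-abelian stabilizers. Moreover, a semistable object on $X$ may become unstable on $S$. The stack on $S$ which carries the category then need not have a good moduli space, and the reduction to formal fibers used in~\cite{Toda,Todb,PaTo} is not available.

\subsection{Rationality of PT categories}
Our main result holds without any condition on $S$ or $\beta$.

\begin{thm}\label{intro:main}\emph{(Theorem~\ref{thm:rational})}
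For each $\beta$ there are finitely many triangulated categories $\cC_1,\ldots,\cC_N$ and rational functions
\[
R_j(q)=\sum_{n\gg-\infty}m_j(n)q^n,\qquad R_j(q)=R_j(1/q),
\]
with the following property. For every $n$, the category $\DT(P_n(X,\beta))$ has a semiorthogonal decomposition consisting of $m_j(n)$ copies of $\cC_j$ for $1\le j\le N$. The poles of $R_j$ in $\mathbb{C}^*$ are roots of unity.
\end{thm}

Hence every invariant which is additive under semiorthogonal decompositions gives a rational, symmetric series. We use multiplicities because, without a finiteness condition, the Grothendieck group of triangulated categories vanishes: $\bigoplus_{\mathbb N}\cC=\langle\cC,\bigoplus_{\mathbb N}\cC\rangle$.

We prove the theorem in arbitrary rank. For a non-zero vector bundle $W$ on $S$, we define in Section~\ref{sec:moduli} a moduli space $P^W_n(X,\beta)$ of PT stable D0-D2-D6 bound states framed by $W$ at infinity. For $W=\oO_S$ it is $P_n(X,\beta)$.

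\begin{thm}\emph{(Theorem~\ref{thm:rational})}
Theorem~\ref{intro:main} holds for $P^W_n(X,\beta)$, with the symmetry replaced by the following one: the multiplicities of the same categories $\cC_j$ for the dual bundle $W^\vee$ are given by $R_j(1/q)$.
\end{thm}

\subsection{Categorical wall-crossing formula}
Fix an ample divisor $H$. For $v=(\beta,n)$ put
\[
d(v)=H\cdot\beta,\qquad \chi(v)=\mathrm{rank}(W)\,n-c_1(W)\cdot\beta .
\]
Let $\pP^{t\pm}(v)$ be the moduli spaces of stable bound states on the two sides of $t\in\mathbb{R}$. In Definition~\ref{def:BPS} we define quasi-BPS categories $\bS(v)_w$ of one dimensional semistable sheaves on $X$, for $w\in\bZ$.

\begin{thm}\label{intro:wcf}\emph{(Theorem~\ref{thm:wcf})}
For every $t>0$ there is a semiorthogonal decomposition
\[
\DT(\pP^{t+}(v))=\bigl\langle\bS(v_1)_{w_1}\otimes\cdots\otimes\bS(v_k)_{w_k}\otimes\DT(\pP^{t-}(v_0))\bigr\rangle .
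\]
It is indexed by the decompositions $v=v_0+\cdots+v_k$ with $k\ge0$ and $\chi(v_i)=t\,d(v_i)>0$ for $i\ge1$, together with integers $w_i$ such that
\[
1>\frac{w_1}{\chi(v_1)}>\cdots>\frac{w_k}{\chi(v_k)}\ge0 .
\]
For $t=0$ there is an equivalence $\DT(\pP^{0+}(v))\simeq\DT(\pP^{0-}(v))$.
\end{thm}

The case $W=\oO_S$ contains the two conjectures above. The theorem also lifts (\ref{eq:numerical}) to an identity between lists of semiorthogonal components, see (\ref{eq:product}).

As in~\cite{Toda}, the symbol $\otimes$ denotes a category on the product stack; we do not prove a K\"unneth formula for it. We also do not treat the walls for two dimensional sheaves on $X$, where the Euler form on $S$ is not symmetric.

\subsection{Approach via heights}
To an object $A$ and a point $z$ of its singular support with a $\mathbb{C}^*$-action $\rho$, we attach an integer $\hgt(A;z,\rho)$. It is the top weight of the constant term of $A$ at $z$. It only depends on $A$ near $z$, so it makes sense in a singular support quotient. We bound heights of Hall products from above, and heights of objects with unstable support from below. Both estimates are pointwise, and they imply Theorem~\ref{intro:wcf} formally.

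Several ingredients come from earlier work. Windows and their weight estimates are due to~\cite{Tel00,HL15,BFK19}. The removal of extremal weights is the method of~\cite{SVdB17,HLS20}, applied to flips in~\cite{KT}. The Hall products are those of Porta-Sala~\cite{PS}. Our quasi-BPS categories and the shape of the decomposition follow~\cite{PaTo,BPT}, where good moduli spaces are assumed. Weight conditions at graded points of a quasi-smooth stack without a good moduli space are used in~\cite{Todd,Tode}, and heights are a microlocal version of these. The last step of the rationality proof follows~\cite{Tod10}.

\subsection{Organization of this paper}
\subsubsection{Plan of the paper}
Section~\ref{sec:height} develops heights. Section~\ref{sec:moduli} introduces the moduli stacks and the quasi-BPS categories. We prove the wall-crossing formula in Section~\ref{sec:wcf} and rationality in Section~\ref{sec:rational}.

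\subsubsection{Notation and convention}
We work over $\mathbb{C}$, and points are $\mathbb{C}$-valued. Components of semiorthogonal decompositions may be zero. For a virtual representation $U$ of a torus and a cocharacter $\rho$, let $\langle\rho,U\rangle$ be the sum of the $\rho$-weights, and put
\[
\eta_\rho(U)=-\langle\rho,U^{\rho<0}\rangle .
\]
For an actual representation, $\mx_\rho(U)$ is the largest weight, with $\mx_\rho(0)=-\infty$. References to~\cite{Toda} use the numbering of the arXiv version.

\section{Heights of objects in DT categories}\label{sec:height}
In this section we define heights and prove the two estimates.

\subsection{DT categories and Koszul charts}
Let $\fM$ be a quasi-smooth derived stack. We assume that it is the union of an increasing sequence of open substacks $[\fU/G]$, where $G$ is a product of general linear groups and $t_0(\fU)$ is quasi-projective with a $G$-linearized ample line bundle. Put $\fg=\mathrm{Lie}(G)$ and $\nN=t_0(\Omega_\fM[-1])$.

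Let $\Coh(\fM)$ be the category of locally bounded complexes with coherent cohomology, and $\Ss(A)\subset\nN$ the singular support~\cite{AG15}. For a conical open substack $\Omega\subset\nN$ of finite type, put
\[
\DT(\Omega)=\Coh(\fM)/\{A:\Ss(A)\cap\Omega=\emptyset\}.
\]
This is the category of~\cite{Toda}, where $\fM$ is replaced by a quasi-compact open substack $\fM_0$ containing the image of $\Omega$. Indeed, restriction between quasi-compact open substacks is a Verdier localization~\cite[Lemma~7.1.6]{Toda}. So for $B\in\Coh(\fM)$, any morphism $A_0\to B|_{\fM_0}$ extends, one open substack at a time, to a morphism $A\to B$. This property implies that $\Coh(\fM)\to\Coh(\fM_0)$ is a Verdier localization.

Let $T\subset G$ be a torus fixing $x\in\fU$. A \emph{$T$-chart} at $x$ is an equivariant presentation of a $T$-stable affine neighborhood $\fU'$ of $x$ as the derived zero locus of a section $s$ of a vector bundle $V$ on a smooth affine scheme $Y$. Such charts exist by~\cite[Proposition~7.3.1]{Toda}. By cutting down $Y$ we can make a chart \emph{minimal}, i.e.\ $ds|_x=0$.

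Let $\bV$ be the total space of $V^\vee$, and $f\colon\bV\to\mathbb{C}$ the pairing with $s$. Koszul duality is an equivalence $\Phi$ from $\Coh([\fU'/T])$ to the category of graded factorizations of $f$ on $[\bV/T]$. It takes singular supports to supports~\cite[Theorem~2.3.3, Proposition~2.3.9]{Toda}.

For a $T$-fixed point $z=(x,\xi)\in\mathrm{Crit}(f)$, let $A_z$ be the total cohomology of the fiber of $\Phi(A)$ at $z$. Explicitly, represent $A$ by a dg-module over the Koszul algebra of $s$ which is a bounded complex of vector bundles on $Y$. Then
\begin{align}\label{eq:fiber}
A_z=H(A|_x,\,d+\xi).
\end{align}
This is a finite dimensional $T$-representation. It is non-zero if and only if $z\in\Ss(A)$. We ignore cohomological shifts below.

\subsection{Constant terms and heights}
Consider the stacks of graded and filtered points
\[
\Grad(\fM)\xleftarrow{\ q\ }\Filt(\fM)\xrightarrow{\ p\ }\fM .
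\]
For $[\fU/G]$ they are the disjoint unions of the stacks $[\fU^0/L]$ and $[\fU^+/P]$ over the conjugacy classes of cocharacters $\lambda$~\cite{HLa,HLb}. Here $\fU^0$ and $\fU^+$ are the derived fixed and attracting loci of $\lambda$, and $L\subset P$ are its Levi and parabolic subgroups. In a chart, $\fU'^0$ and $\fU'^+$ are the zero loci of $s$ in $(Y^0,V^{\lambda=0})$ and $(Y^+,V^{\lambda\ge0})$. In particular $q$ is quasi-smooth. A point of $t_0(\Omega_{\Grad(\fM)}[-1])$ is a graded point $(z,\lambda)$ of $\nN$.

\begin{defi}
For $A\in\Coh(\fM)$, let $\CT_j(A)$ be the weight $j$ part of the ind-coherent sheaf $q_*p^!A$. The height of $A$ at a graded point $(z,\lambda)$ of $\nN$ is
\[
\hgt(A;z,\lambda)=\sup\{j:(z,\lambda)\in\Ss(\CT_j(A))\}.
\]
\end{defi}

\begin{lem}\label{lem:CT}
The object $\CT_j(A)$ lies in $\Coh(\Grad(\fM))$, and on a quasi-compact open substack it vanishes for $j\gg0$. Let $T$ contain $\lambda$ and fix $z$. In any $T$-chart,
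\begin{align}\label{eq:height}
\hgt(A;z,\lambda)=\mx_\lambda(A_z)-\eta_\lambda(T_xY-\fg).
\end{align}
If this number $j$ is finite, then in the chart $(Y^0,V^{\lambda=0})$ we have an isomorphism of $T$-representations
\begin{align}\label{eq:top}
\CT_j(A)_z\cong A_z^{\rm top}\otimes\det(T_xY-\fg)^{\lambda<0},
\end{align}
where $A_z^{\rm top}$ is the part of largest $\lambda$-weight.
\end{lem}
\begin{proof}
Let $\iota\colon\bV^+\to\bV$ and $\pi\colon\bV^+\to\bV^0$ be the maps from the attracting locus. By~\cite[Lemmas~2.4.4, 2.4.6, 2.4.7]{Toda} and flat base change, the functors $q_*p^!$ and $p_*q^*$ for the diagram $\fU'^0\leftarrow\fU'^+\to\fU'$ correspond under $\Phi$ to
\begin{align}\label{eq:koszulfunctors}
\pi_*\bigl(\iota^*(-)\otimes\det N_{Y^+/Y}\bigr),\qquad
\iota_*\pi^*\bigl((-)\otimes\det(V^{\lambda>0})^\vee\bigr).
\end{align}
The preimage of $\fU'^0$ in $\fU^+$ is $\fU'^+$. To pass to the stacks, we twist by the canonical bundle of $G/P$, whose fiber is $\det(\fg^{\lambda<0})^\vee$, and take the Lie algebra cohomology of $\fg^{\lambda>0}$.

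Filter by the Chevalley-Eilenberg degree and by the powers of the ideal of $\bV^0\subset\bV^+$. This gives a filtration of $\Phi(q_*p^!A)$ with associated graded
\[
\Phi(A)|_{\bV^0}\otimes\det(T_Y-\fg)^{\lambda<0}\otimes\Sym\bigl((T_\bV^{\lambda>0})^\vee\bigr)\otimes{\textstyle\bigwedge}\bigl((\fg^{\lambda>0})^\vee\bigr).
\]
The product of the last two factors has non-positive weights and finite rank in each weight, and its weight zero part is $\oO$. All the assertions follow.
\end{proof}

Thus the height is finite exactly when $z\in\Ss(A)$, and for $z\in\Omega$ it is defined on $\DT(\Omega)$. An upper bound on heights defines a thick subcategory. Tensoring with a line bundle $\mathcal L$ adds $\langle\lambda,\mathcal L|_x\rangle$ to the height.

\begin{cor}\label{cor:height}
Heights have the following properties.
\begin{enumerate}
\item[(i)] Let $\lambda,\rho$ be cocharacters of $T$. Suppose that no weight of $H^0(\bT_\fM|_x)\oplus\fg$ is positive on one of them and negative on the other. If $j\ge\hgt(A;z,\lambda)$, then $\hgt(\CT_j(A);z,\rho)\le\hgt(A;z,\rho)$.
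\item[(ii)] If $\rho_1,\rho_2$ act on different factors of a product stack, then $\hgt(A;z,\rho_1+\rho_2)\le\hgt(A;z,\rho_1)+\hgt(A;z,\rho_2)$.
\item[(iii)] For $\bD=\mathcal{H}om(-,\oO_\fM)$ we have $\hgt(\bD A;z,\rho)=\hgt(A;z,-\rho)+\langle\rho,\bT_\fM|_x\rangle$.
\end{enumerate}
\end{cor}
\begin{proof}
(i) In a minimal chart, the assumption applies to $U=T_xY-\fg$. So $\eta_\rho(U)=\eta_\rho(U^{\lambda=0})-\langle\rho,U^{\lambda<0}\rangle$. Now use (\ref{eq:height}) and (\ref{eq:top}).

(ii) Use (\ref{eq:height}) in a product chart.

(iii) Grothendieck duality and (\ref{eq:fiber}) give $(\bD A)_z\cong A_z^\vee\otimes\det V|_x^\vee$. Now use (\ref{eq:height}) and $\bT_\fM|_x=T_xY-V|_x-\fg$.
\end{proof}

\subsection{Heights of Hall products}
Let $\fZ\subset\Grad(\fM)$ be open and closed, and assume that $\fS=q^{-1}(\fZ)$ is proper over $\fM$. For simplicity we assume that in each presentation $\fZ$ involves one conjugacy class $\lambda$. The functor
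\[
\Hall=p_*q^*\colon\Coh(\fZ)_j\to\Coh(\fM)
\]
on objects of weight $j$ has the right adjoint $\CT_j$.

Let $(z,\rho)$ be a graded point of $\nN$. Consider the points of $\Filt(\nN)$ over $z$ which lie over $\fS$ and are preserved by $\rho$. The associated graded $z_0$ of such a filtration carries two commuting cocharacters $\lambda$ and $\rho$.

\begin{prop}\label{prop:hall}
For $A\in\Coh(\fZ)_j$ we have
\begin{align}\label{eq:hall}
\hgt(\Hall(A);z,\rho)\le\max\bigl\{\hgt(A;z_0,\rho)-\eta_\rho(\bT_\fM|_{z_0}^{\lambda>0})\bigr\},
\end{align}
where the maximum is taken over these filtrations.

Suppose that $(z,\rho)$ itself lies over $\fZ$, and that every filtration other than the split one defined by $\rho$ contributes less than $j$. Then $\dim\CT_j(\Hall(A))_z=\dim A_z$ in the chart $(Y^0,V^{\lambda=0})$.
\end{prop}

Taking $\rho$ trivial, we see that each point of $\Ss(\Hall(A))$ has a filtration whose associated graded lies in $\Ss(A)$.

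\begin{proof}
Write $z=(x,\xi)$. Choose $[\fU/G]$ containing the associated gradeds of all the points of $p^{-1}(x)$. Over a neighborhood of $x$, the stack $\fS$ then pulls back to $G\times^P\fU^+$. The map from this scheme to $G/P\times\fU$ is a monomorphism on truncations. It is proper over this neighborhood, so it is a closed immersion there. Let $B$ be the push-forward of $q^*A$ to $G/P\times\fU'$, for a small $\rho$-chart $\fU'$ at $x$.

\emph{Step 1.} Koszul duality is given by the same formula on $G/P\times\fU'$. It commutes with push-forward along $G/P$, as one sees from a finite \v{C}ech complex. So $\Hall(A)_z$ is the hypercohomology of the $\bZ/2$-graded complex $K=\Phi(B)|_{G/P\times\{z\}}$.

Stratify $G/P$ by the attracting sets of the $\rho$-fixed components $Z$. Let $N^\pm$ be the positive and negative parts of the normal bundle of $Z$. The local cohomology of $K$ along the stratum has a filtration, finite in each weight, with associated graded
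\[
\mathbf{R}\Gamma\bigl(Z,\,K|_Z\otimes\det N^-\otimes\Sym(N^-\oplus(N^+)^\vee)\bigr).
\]
Let $\hgt'$ denote heights on the quotient of a scheme by $\rho$, so that the term $\fg$ is absent from (\ref{eq:height}). We obtain
\begin{align}\label{eq:step1}
\hgt(\Hall(A);z,\rho)\le\max_{g\in(G/P)^\rho}\hgt'(B;(g,z),\rho)+\eta_\rho(\fg).
\end{align}

\emph{Step 2.} By Lemma~\ref{lem:CT}, each term on the right may be computed in any chart. It is $-\infty$ unless $g$ is a filtration of $x$. After conjugating $\lambda$, we may assume that $g$ is the identity coset and that $\lambda$ commutes with $\rho$.

Choose a chart $(Y,V)$ at $x_0=\lim_{c\to0}\lambda(c)x$ which is equivariant for both cocharacters. It contains $x$. Let $U^-$ be the opposite unipotent radical. Consider the open embedding
\[
U^-\times\fU\to G/P\times\fU,\qquad (u,y)\mapsto(uP,uy).
\]
Near $(1,x)$, it pulls $B$ back to the exterior product of $\oO_{U^-}$ with the scheme-level object $p_*q^*A$. The latter is described by (\ref{eq:koszulfunctors}). Its fiber at $z$ vanishes unless $z\in\bV^+$, that is, unless the filtration lifts to $z$. In that case the fiber is a subquotient of
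\begin{align}\label{eq:koszul}
A_{z_0}\otimes\det(V^{\lambda>0})^\vee\otimes{\textstyle\bigwedge}\bigl((T_Y^{\lambda<0})^\vee\oplus V^{\lambda>0}\bigr)\big|_{x_0},
\end{align}
by the Koszul resolution of $\bV^+$. Therefore the corresponding term in (\ref{eq:step1}) is at most
\[
\mx_\rho(A_{z_0})+\eta_\rho\bigl(V^{\lambda>0}+T_Y^{\lambda<0}\bigr)-\eta_\rho\bigl(T_Y+\fg^{\lambda<0}\bigr)+\eta_\rho(\fg).
\]
By (\ref{eq:height}) for $\fZ$, this equals the term in (\ref{eq:hall}).

\emph{Step 3.} For the last assertion we have $\rho=\lambda$. The split filtration is the identity coset, which is an isolated fixed point of $G/P$. By assumption, only this point contributes to height $j$ in Step~1, and it contributes the top part of the fiber of $B$. By (\ref{eq:top}), the dimension of that part depends only on the induced chart of the fixed locus. This chart is the same in Steps~1 and~2. In (\ref{eq:koszul}) the top $\lambda$-weight occurs only in the top exterior degree, so it survives. Its dimension is $\dim A_z$.
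\end{proof}

\subsection{Objects supported on a stratum}
\begin{lem}\label{lem:width}
Let $(z,\rho)$ be a graded point with $z\in\Ss(A)$. Assume that $\mathrm{Lie}(\mathrm{Aut}(z))$ has no negative $\rho$-weight. Assume also that every filtration of a point of $\Ss(A)$ with associated graded $(z,-\rho)$ is split. Then
\[
\hgt(A;z,\rho)+\hgt(A;z,-\rho)\ge-\eta_{-\rho}(\bT_\fM|_x).
\]
\end{lem}
\begin{proof}
In a $\rho$-chart, let $R\subset\bV$ consist of the points which flow to $z$ under $-\rho$. We identify it with a representation with negative weights. Let $U^-\subset G$ be the unipotent group with Lie algebra $\fg^{\rho<0}$. The assumptions say that the orbit $U^-z\subset R$ has tangent space $\fg^{\rho<0}$ at $z$, and that it contains $R\cap\Ss(A)$.

Choose a $\rho$-stable linear complement $N\subset R$ to this tangent space. Then $N\cap U^-z=\{z\}$, because $z$ is isolated in this intersection and all its points flow to $z$.

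Since $f|_N=0$, the restriction $K=\Phi(A)|_N$ is a $\bZ/2$-graded complex of free modules. Its cohomology is supported at $z$, and hence is finite dimensional. The Koszul resolution of $z$ gives a spectral sequence $H(K)\otimes\bigwedge N^\vee\Rightarrow A_z\neq0$. The smallest weight on the left occurs only in exterior degree zero, and the largest one only in the top degree. Both survive, so
\[
\mx_\rho(A_z)+\mx_{-\rho}(A_z)\ge\eta_\rho(N)=\eta_\rho(T_xY+V|_x^\vee-\fg).
\]
Now apply (\ref{eq:height}) to $\rho$ and to $-\rho$.
\end{proof}

\section{D0-D2-D6 bound states of arbitrary rank}\label{sec:moduli}
We extend the description of bound states in~\cite[Theorem~4.1.3]{Toda} to any framing bundle $W$. We then define quasi-BPS categories in terms of heights.

\subsection{Moduli stacks of framed objects}
Let $\fM(v)$ be the derived stack of sheaves $F\in\Coh_{\le1}(S)$ of class $v=(\beta,n)$. Note that $\chi(v)=\chi(W^\vee\otimes F)$. Let $\fM^\dag(v)$ be the derived stack of pairs $\sigma\colon W\to F$. Its tangent complex fits into a triangle
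\begin{align}\label{eq:tangent}
\RHom(W,F)\to\bT_{\fM^\dag(v)}\to\RHom(F,F)[1].
\end{align}
Both stacks are quasi-smooth. The frame bundles of $H^0(F(mH))$ for $m\gg0$ give presentations as in Section~\ref{sec:height}. The virtual dimension of $\RHom(F,F')[1]$ is $\beta_F\cdot\beta_{F'}$, where $\beta_F$ is the curve class of $F$.

Consider the category of diagrams
\begin{align}\label{eq:diagram}
0\to W\otimes C\to\uU\to F\otimes\omega_S^{-1}\to0,\qquad\phi\colon\uU\to F,
\end{align}
where $C$ is a finite dimensional vector space. It is abelian by the snake lemma, since torsion sheaves have no non-zero map to $W$. Objects with $C=0$ are called \emph{unframed}. They are the compactly supported sheaves of dimension at most one on $X$. Objects with $C=\mathbb{C}$ are called \emph{framed}, and their isomorphisms are required to be the identity on $C$. They are surface analogues of ADHM sheaves~\cite{Dia12}.

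As in~\cite[Section~4.5]{Toda}, a framed object defines a complex $\overline\pi^*\uU\to\overline\pi^*F(S_\infty)$ on the projective completion $\overline\pi\colon\overline X\to S$. Its restriction to the divisor $S_\infty$ at infinity is $W$.

\begin{lem}
The stacks $t_0(\Omega_{\fM(v)}[-1])$ and $t_0(\Omega_{\fM^\dag(v)}[-1])$ are the stacks of unframed and of framed objects of class $v$, respectively.
\end{lem}
\begin{proof}
The unframed case is the spectral correspondence. In the framed case, Serre duality identifies a point over $\sigma$ with a morphism $F\otimes\omega_S^{-1}\to\mathrm{Cone}(\sigma)$. This holds in families, and the mapping space is discrete by quasi-smoothness. As $\mathrm{Cone}(\sigma)$ is the fiber of $\sigma[1]$, a point of this space is a map $e\colon F\otimes\omega_S^{-1}\to W[1]$ with a null-homotopy of $\sigma[1]\circ e$. This is an extension $\uU$ together with an extension $\phi$ of $\sigma$.
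\end{proof}

By the Rees construction, graded and filtered points of these stacks are graded and filtered objects, with the framing in degree zero. The pieces of higher weight are the subobjects.

\subsection{Stability}
Put $\mu(v)=\chi(v)/d(v)$, with $\mu=\infty$ for zero dimensional sheaves. Let $\mM(v)$ be the stack of $\mu$-semistable unframed objects. A framed object is \emph{$t$-semistable} if its non-zero unframed subobjects have $\mu\le t$ and its non-zero unframed quotients have $\mu\ge t$. Let $\pP^t(v)$ be the stack of such objects. We define
\[
\pP^{t-}(v)\subset\pP^t(v)\supset\pP^{t+}(v)
\]
by the absence of unframed subobjects, respectively quotients, of slope $t$. These are conical open substacks. Indeed, having a subobject of a given class is a closed condition, and only finitely many classes destabilize a bounded family.

\begin{lem}\label{lem:bounded}
For each $\beta$ there is a constant $c$ with the following property. If $t\ge0$ and (\ref{eq:diagram}) is $t$-semistable of curve class $\beta$, then the Harder-Narasimhan slopes of the sheaf $F$ lie in $[-c,t+c]$.
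\end{lem}
\begin{proof}
Semistable sheaves of degree at most $H\cdot\beta$ form a bounded family, up to twists by $H$. So there is $c_0>0$ such that, for such sheaves,
\begin{itemize}
\item $H^1(W^\vee\otimes F')=0$ if $\mu(F')>c_0$;
\item $\Hom(W,F'')=0$ if $\mu(F'')<-c_0$;
\item $\Hom(F'\otimes\omega_S^{-1},F'')=0$ if $\mu(F')>\mu(F'')+c_0$.
\end{itemize}
Put $c=(H\cdot\beta+2)c_0$. Suppose that a slope lies outside $[-c,t+c]$. Then there is a step $F'$ of the Harder-Narasimhan filtration, with quotient $F''$, such that $\Hom(F'\otimes\omega_S^{-1},F'')=0$ and one of the following holds.

In the first case, $F'\ne0$ has all slopes greater than $t+c_0$. Then the extension $\uU$ splits over $F'\otimes\omega_S^{-1}$, so $F'$ is an unframed subobject. In the second case, $F''\neq0$ has all slopes less than $-c_0$. Then $\uU\to F''$ factors through $F''\otimes\omega_S^{-1}$, so $F''$ is an unframed quotient. Both cases contradict semistability.
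\end{proof}

Hence $\pP^t(v)$ is of finite type, and so is $\mM(v)$ by the same argument. For fixed $\beta$, the stack $\pP^0(\beta,n)$ is empty for $|n|\gg0$. For $n\ll0$, all the stacks $\pP^t(\beta,n)$ with $t\ge0$ are empty.

The framed factor of a strictly $t$-semistable object is again $t$-semistable. So each $v$ has only finitely many walls $t\ge0$, and $\pP^t(v)$ is constant between them.

\begin{defi}
We put $P^W_n(X,\beta)=\pP^t(\beta,n)$ for $t\gg0$.
\end{defi}

Its points are the framed objects with no zero dimensional subobject and no one dimensional unframed quotient. Those with split extension $\uU$ are the maps from the pull-back of $W$ to a pure sheaf on $X$ with zero dimensional cokernel. For $W=\oO_S$ we recover $P_n(X,\beta)$ and its DT category, by~\cite[Theorems~4.1.3, 4.2.10]{Toda}.

\subsection{Quasi-BPS categories}
Consider a product of stacks $\mM(v_i)$ and one open substack $\Omega\subset\pP^t(v_0)$. Let $z$ be a point of it, and suppose that its $i$-th component splits as $F\oplus E'$ with $F\ne0$ unframed. Then $F$ is semistable, of slope $\mu(v_i)$, or of slope $t$ for the framed factor. Let $\rho_F$ act with weight one on $F$ and trivially elsewhere. For $\varepsilon=\pm1$ put
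\[
h_i^\varepsilon(A;z,F)=\hgt(A;z,\varepsilon\rho_F)-\tfrac12\beta_F^2 .
\]
For $D\in\NS(S)_{\mathbb{R}}$, we write $h_i^\varepsilon\le D$ for the condition that $h_i^\varepsilon(A;z,F)\le D\cdot\beta_F$ for all $(z,F)$. The condition $h_i^\varepsilon<D$ is defined similarly. We put $h_i^\varepsilon=0$ when $F=0$.

\begin{defi}\label{def:BPS}
Let
\[
\bS(v_1)_{D_1}\otimes\cdots\otimes\bS(v_k)_{D_k}\otimes\DT(\Omega)\subset\DT\bigl(\mM(v_1)\times\cdots\times\mM(v_k)\times\Omega\bigr)
\]
be the full subcategory defined by $h_i^+\le D_i$ and $h_i^-\le-D_i-\beta_i$ for $1\le i\le k$. For $w\in\bZ$, we write $\bS(v)_w$ for the factor $\bS(v)_D$ with $D=K_S/2+wH/d(v)$.
\end{defi}

Tensoring with $\det\mathbf{R}\Gamma(F(C))\otimes\det\mathbf{R}\Gamma(F)^{-1}$ gives equivalences
\begin{align}\label{eq:shift}
\bS(v)_D\simeq\bS(v)_{D+C},\qquad C\in\NS(S).
\end{align}
We will also use the following remark on an unframed factor of class $\beta$, with scalar cocharacter $\rho_0$. We have
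\begin{align}\label{eq:central}
h^\varepsilon\le D,\ h^{-\varepsilon}\le-D-\beta\iff h^\varepsilon\le D,\ \text{$A$ has $\varepsilon\rho_0$-weight } D\cdot\beta+\tfrac12\beta^2 .
\end{align}
One direction follows by taking $F$ to be the whole object. The other follows from $-\rho_F=\rho_{E'}-\rho_0$.

\section{Categorical wall-crossing formula}\label{sec:wcf}
Fix $t\ge0$ and a framed class $v=(\beta,n)$. In order to iterate, we also fix a product $\fB$ of stacks $\fM(u_i)$, and put $\Omega_\fB=\prod\mM(u_i)$. We call these the \emph{passive factors}. We work in
\[
\dD=\DT(\Omega_\fB\times\pP^t(v)),
\]
and $h^\pm$ refers to the framed factor. Put $\tau_+=t$ and $\tau_-=0$.

\subsection{Semiorthogonal decompositions via Hall products}
Fix $\varepsilon$. Let $v=v_1+v_2$ with $v_1$ unframed of slope $t$; there are finitely many such decompositions. The cocharacter $\lambda$ of weight $\varepsilon$ on the first summand makes $\fZ=\fB\times\fM(v_1)\times\fM^\dag(v_2)$ an open and closed substack of the stack of graded points. The stack $\fS$ is closed in a relative Quot scheme, so $p$ is proper.

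An extension of objects of classes $v_1$ and $v_2$ is semistable if and only if both objects are. By Lemma~\ref{lem:CT} and Proposition~\ref{prop:hall}, the adjoint functors $\Hall$ and $\CT_j$ therefore descend to the DT categories. For $D\in\NS(S)_{\mathbb{R}}$, let
\[
\kK(v_1)\subset\DT(\Omega_\fB\times\mM(v_1)\times\pP^t(v_2))
\]
be defined by
\[
h_1^\varepsilon\le D,\qquad h_1^{-\varepsilon}\le-D-\beta_1,\qquad h_2^\varepsilon<D+\beta_1 .
\]
Its objects have weight $j=D\cdot\beta_1+\beta_1^2/2$. So it is zero unless $j\in\bZ$.

\begin{prop}\label{prop:sod}
The functor $\Hall$ is fully-faithful on $\kK(v_1)$, and
\[
\{h^\varepsilon\le D\}=\bigl\langle\{h^\varepsilon<D\},\ \Hall(\kK(v_1))\bigr\rangle,
\]
where the classes $v_1$ are ordered by increasing $d(v_1)$.

If $D+D'+\beta+\tau_\varepsilon H\in\mathbb{R}_{\ge0}H$, this remains true after imposing $h^{-\varepsilon}\le D'$ on the framed factor of every term. It also remains true after imposing upper bounds on the heights of the passive factors.
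\end{prop}
\begin{proof}
Number the classes $v_1$ by increasing degree. Let $\dD_i\subset\{h^\varepsilon\le D\}$ consist of the objects for which the inequality is strict whenever the class of $F$ comes after the $i$-th one. Thus $\dD_0=\{h^\varepsilon<D\}$. Let $v_1$ be the $i$-th class. The kernel of $\CT_j$ on $\dD_i$ is $\dD_{i-1}$.

\emph{Step 1. $\CT_j$ maps $\dD_i$ to $\kK(v_1)$.} Let $B\in\dD_i$ and $A=\CT_j(B)$. Let $E_1,E_2$ be objects of classes $v_1,v_2$, with unframed summands $F_1,F_2$. By (\ref{eq:tangent}), the weights occurring in Corollary~\ref{cor:height}~(i) are differences of weights of summands, where the framing has weight zero. So that corollary applies to the cocharacters $\varepsilon\rho_{F_1}$, $\varepsilon\rho_{E_1\oplus F_2}$ and $-\varepsilon\rho_{F_2}$, and to those of the passive factors.

The first cocharacter gives $h_1^\varepsilon\le D$, and then (\ref{eq:central}) gives $h_1^{-\varepsilon}\le-D-\beta_1$. The second one is $\lambda+\varepsilon\rho_{F_2}$. Since $d(E_1\oplus F_2)>d(v_1)$, it gives
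\[
j+\hgt(A;\varepsilon\rho_{F_2})<D\cdot(\beta_1+\beta_{F_2})+\tfrac12(\beta_1+\beta_{F_2})^2 .
\]
This is the condition $h_2^\varepsilon<D+\beta_1$. The remaining cocharacters show that $A$ inherits from $B$ any bound $h^{-\varepsilon}\le D'$ and any bound on the passive factors.

\emph{Step 2. $\Hall$ maps $\kK(v_1)$ to $\dD_i$.} Let $A\in\kK(v_1)$, and consider a semistable object $F\oplus E'$. A filtration preserved by $\rho_F$ has graded pieces $F_1\oplus E_1'$ and $F_2\oplus E_2'$. Here $F_a$ is a subquotient of $F$ and $E_a'$ is a subquotient of $E'$. Write $\gamma_a$ and $\gamma_a'$ for their curve classes. By (\ref{eq:tangent}), the correction term in (\ref{eq:hall}) is
\[
\eta_\rho(\bT^{\lambda>0})=
\begin{cases}
\gamma_1'\cdot\gamma_2,&\rho=\varepsilon\rho_F,\\
\gamma_1\cdot(\gamma_2'+\tau_\varepsilon H),&\rho=-\varepsilon\rho_F .
\end{cases}
\]
Here we used $\chi(F_1)=tH\cdot\gamma_1$. By Corollary~\ref{cor:height}~(ii), the contribution of the filtration to $h^\varepsilon(\Hall(A))$ is at most
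\[
h_1^\varepsilon(A)+h_2^\varepsilon(A)-\beta_1\cdot\gamma_2\le D\cdot\beta_F .
\]
This inequality is strict unless $F_2=0$. If $F_2=0$ and $d(F)\ge d(v_1)$, then $E_1'=0$. In that case $F$ has class $v_1$ and the filtration is the split one. Hence $\Hall(A)\in\dD_i$. Moreover the last part of Proposition~\ref{prop:hall} applies, so at all semistable points
\begin{align}\label{eq:dim}
\dim\CT_j(\Hall(A))_z=\dim A_z .
\end{align}

Similarly, the contribution to $h^{-\varepsilon}(\Hall(A))$ is at most
\[
h_1^{-\varepsilon}(A)+h_2^{-\varepsilon}(A)-\gamma_1\cdot(\beta_2+\tau_\varepsilon H)\le-(D+\beta+\tau_\varepsilon H)\cdot\gamma_1+h_2^{-\varepsilon}(A).
\]
For $D'$ as in the statement, this is at most $D'\cdot\beta_F$ if $h_2^{-\varepsilon}\le D'$. For a cocharacter of a passive factor the correction term vanishes, so those bounds are preserved too.

\emph{Step 3. Full faithfulness.} For $B\in\dD_i$, let $c_B\colon\Hall\CT_j(B)\to B$ be the counit. The map $\CT_j(c_B)$ is a split epimorphism. By Step~1 and (\ref{eq:dim}), it is an isomorphism.

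Let $u\colon A\to\CT_j\Hall(A)$ be the unit for $A\in\kK(v_1)$. Since $c_{\Hall(A)}\circ\Hall(u)$ is the identity, $\CT_j\Hall(u)$ is an isomorphism. The cone of $u$ lies in $\kK(v_1)$, so it vanishes by (\ref{eq:dim}).

Therefore $\dD_i=\langle\dD_{i-1},\Hall(\kK(v_1))\rangle$. Both adjoint functors preserve the additional conditions, which proves the last assertions.
\end{proof}

\subsection{Window theorem}
Put $\Omega_+=\pP^{t-}(v)$ and $\Omega_-=\pP^{t+}(v)$. Thus $\Omega_\varepsilon$ consists of the semistable objects having no filtration of the above kind with sign $\varepsilon$.

\begin{prop}\label{prop:window}
Suppose that $D^++D^-+\beta+\tau_\varepsilon H=0$. Suppose also that $D^+\cdot\gamma\notin\frac12\bZ$ for all effective classes $\gamma\ne0$ with $H\cdot\gamma\le d(v)$. Then the restriction functor
\[
\wW=\{h^+\le D^+,\ h^-\le D^-\}\to\DT(\Omega_\fB\times\Omega_\varepsilon)
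\]
is an equivalence. It identifies the subcategories defined by upper bounds on the heights of the passive factors.
\end{prop}
\begin{proof}
Let $\cC\subset\dD$ be the kernel of the restriction to $\Omega_\fB\times\Omega_\varepsilon$. It is stable under $\bD$. By Proposition~\ref{prop:hall}, it contains all the Hall products of sign $\varepsilon$.

The subcategories $\{h^\varepsilon\le D^\varepsilon+\nu H\}$ for $\nu\ge0$ exhaust $\dD$, by Lemma~\ref{lem:CT}. They jump at a discrete set of values of $\nu$. So by Proposition~\ref{prop:sod}, the category $\dD'=\{h^\varepsilon\le D^\varepsilon\}$ is a semiorthogonal component of $\dD$ whose complement lies in $\cC$.

We have $\langle\rho_F,\bT\rangle=tH\cdot\beta_F$. Hence Corollary~\ref{cor:height}~(iii) gives
\[
\bD\dD'=\{h^{-\varepsilon}\le D^\varepsilon-\varepsilon tH\},\qquad
\bD\wW=\bD\dD'\cap\{h^\varepsilon\le D^{-\varepsilon}+\varepsilon tH\}.
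\]
The second part of Proposition~\ref{prop:sod} now shows that $\bD\wW$ is a semiorthogonal component of $\bD\dD'$ whose complement lies in $\cC$. It follows that $\dD/\cC\simeq\wW/(\wW\cap\cC)$.

We show that $\wW\cap\cC=0$. First let $\varepsilon=+$. Each semistable object $E$ has a maximal unframed subobject $F$ of slope $t$, and $E'=E/F$ lies in $\Omega_+$. Suppose that $0\ne A\in\cC$. Choose a semistable point of $\Ss(A)$ with $d(F)$ minimal. Then $F\neq0$. Since $\Ss(A)$ is closed, it also contains the point $z$ with framed component $F\oplus E'$.

We check the assumptions of Lemma~\ref{lem:width} for $\rho=\rho_F$. First, $\Hom(F,E')=0$. Next, consider an extension $0\to E'\to E_1\to F\to0$ lying in $\Ss(A)$. The maximal unframed subobject of $E_1$ of slope $t$ meets $E'$ trivially, so it injects into $F$. By minimality its degree is at least $d(F)$. Hence it maps isomorphically to $F$, and the extension splits.

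For $\varepsilon=-$, the same argument applies with maximal quotients in place of maximal subobjects. In both cases Lemma~\ref{lem:width} gives
\[
h^+(A;z,F)+h^-(A;z,F)\ge-\beta_F\cdot(\beta_{E'}+\tau_\varepsilon H)-\beta_F^2=(D^++D^-)\cdot\beta_F .
\]
As $D^+\cdot\beta_F\notin\frac12\bZ$, we conclude that $A\notin\wW$.

Finally let $A\in\wW$. Fix a sign and a class of summands for a passive factor, and let $j$ be the maximum of the corresponding heights over $\Omega_\fB\times\pP^t(v)$. If $j$ is finite, the constant term $\CT_j(A)$ is non-zero. By Corollary~\ref{cor:height}~(i), it lies in the window for the new passive factors. So its restriction to $\Omega_\varepsilon$ is non-zero, and the maximum $j$ is attained over $\Omega_\fB\times\Omega_\varepsilon$. This proves the last assertion.
\end{proof}

\subsection{Proof of the wall-crossing formula}
\begin{thm}\label{thm:wcf}
Theorem~\ref{intro:wcf} holds. It also holds after inserting the same factors $\bS(u_1)_{D_1}\otimes\cdots\otimes\bS(u_m)_{D_m}$ in every term.
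\end{thm}
\begin{proof}
Let $Q$ be the set of rational numbers with denominator at most $d(v)$. We may assume that $t\in Q$, since otherwise $\pP^{t+}(v)=\pP^{t-}(v)$. Fix $0<\delta\ll1$. For $C\in\NS(S)$ and $\nu\in Q$, put
\[
\wW(v,C,\nu)=\bigl\{h^+<\tfrac12K_S+C+\nu H,\ \ h^-\le-\tfrac12K_S-C-\beta-(t-\delta)H\bigr\}.
\]
Since $\gamma\cdot(\gamma+K_S)/2$ is an integer for every $\gamma$, the first condition is equivalent to $h^+\le K_S/2+C+(\nu-\delta)H$. So Proposition~\ref{prop:window} gives
\[
\wW(v,C,0)\simeq\DT(\Omega_\fB\times\pP^{t-}(v)),\qquad
\wW(v,C,t)\simeq\DT(\Omega_\fB\times\pP^{t+}(v)).
\]
This settles the case $t=0$.

Let $\nu>0$. Apply Proposition~\ref{prop:sod} with $\varepsilon=+$ and $D=K_S/2+C+\nu_1H$, for each $\nu_1\in Q\cap[0,\nu)$. Its hypothesis on $D'$ holds because $\nu_1+\delta>0$. We obtain a semiorthogonal decomposition of $\wW(v,C,\nu)$ into $\wW(v,C,0)$ and the categories
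\[
\bS(v_1)_{K_S/2+C+\nu_1H}\otimes\wW(v-v_1,C+\beta_1,\nu_1),\qquad w_1=\nu_1d(v_1)\in\bZ .
\]
Now regard $\mM(v_1)$ as a passive factor and repeat. The process stops because the degree decreases. Starting from $\wW(v,0,t)$, it produces the sequences $t>\nu_1>\cdots>\nu_k\ge0$. Finally we remove the integral divisors by (\ref{eq:shift}), and note that $\nu_i/t=w_i/\chi(v_i)$. Every step respects the conditions on the passive factors.
\end{proof}

Crossing the finitely many walls $t>0$ in turn, we obtain the following.

\begin{cor}\label{cor:all}
The category $\DT(P^W_n(X,\beta))$ has a semiorthogonal decomposition with components
\begin{align}\label{eq:component}
\bS(v_1)_{w_1}\otimes\cdots\otimes\bS(v_k)_{w_k}\otimes\DT(\pP^{0+}(v_0)).
\end{align}
Here $\sum v_i=(\beta,n)$ and $0\le w_i<\chi(v_i)$, and the pairs $(\mu(v_i),w_i/d(v_i))$ strictly decrease in the lexicographic order.
\end{cor}

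\section{Application to the rationality}\label{sec:rational}
We show that the categories (\ref{eq:component}) fall into finitely many equivalence classes, and then count them. A superscript $\vee$ indicates that $W$ is replaced by $W^\vee$. For $v=(\beta,n)$ we put $v^\vee=(\beta,-n)$, so that $\chi^\vee(v^\vee)=-\chi(v)$.

\subsection{Periodicity and duality}
\begin{prop}\label{prop:symmetry}
Up to equivalence, a category of the form (\ref{eq:component}) is unchanged by permuting the factors $\bS$. It is also unchanged by each of the following replacements in a single factor:
\begin{enumerate}
\item[(i)] $\bS(v)_w$ by $\bS(v)_{w+d(v)}$ or by $\bS(v)_{w+\chi(v)}$;
\item[(ii)] $\bS(\beta,n)_w$ by $\bS(\beta,n+H\cdot\beta)_w$;
\item[(iii)] $\bS(v)_w$ by $\bS^\vee(v^\vee)_{-w}$;
\item[(iv)] $\DT(\pP^{0+}(v))$ by $\DT(\pP^{\vee,0+}(v^\vee))$.
\end{enumerate}
\end{prop}
\begin{proof}
(i) The first replacement is (\ref{eq:shift}) with $C=H$. For the second, tensor with $\det\RHom(W,F)$. This line bundle has weight $\mu(v)H\cdot\gamma$ on a summand of class $\gamma$.

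(ii) The equivalence $F\mapsto F(H)$ preserves semistability and heights.

(iii) On pure sheaves, $F\mapsto F^\vee=\mathcal{E}xt^1(F,\omega_S)$ is an equivalence of derived stacks. It matches semistable objects and negates cocharacters. So it exchanges $h^+$ and $h^-$, and takes $\bS(v)_D$ to $\bS^\vee(v^\vee)_{-D-\beta}$. Now apply (\ref{eq:shift}) with $C=K_S+\beta$.

(iv) We use linear Koszul duality in the following form~\cite[Proposition~4.6.5, Lemma~4.6.13, Proposition~4.6.14]{Toda}. Let $\fM_0$ be a quasi-smooth QCA stack with a central $\mathbb{C}^*$, and $\mathfrak E$ a perfect complex on it of amplitude $[-1,0]$ and weight $\pm1$. Then there is an equivalence
\[
\Psi\colon\Coh(\mathrm{Spec}\Sym\mathfrak E)\xrightarrow{\sim}\Coh(\mathrm{Spec}\Sym(\mathfrak E^\vee[1])).
\]
The two classical $(-1)$-shifted cotangent stacks are isomorphic over $\fM_0$. Under this isomorphism, $\Psi$ matches the singular support conditions which are conical for both fiberwise actions.

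Take $\fM_0$ to be a product of sufficiently large quasi-compact open substacks of $\fB$ and of the stack of pure sheaves of class $v$. Take $\mathfrak E=\RHom(W,F)^\vee$. By Serre duality, $\mathfrak E^\vee[1]=\RHom(W^\vee,F^\vee)^\vee$. We thus get an isomorphism from framed objects for $W$ to framed objects for $W^\vee$, lying over $F\mapsto F^\vee$.

Passing to filtered points, this isomorphism exchanges saturated unframed subobjects with pure unframed quotients, and it negates their slopes. These suffice to test stability. Indeed, the saturation of an unframed subobject is a subobject, because $\mathrm{Ext}^1(Q,W)=0$ for zero dimensional $Q$. So $\pP^{0+}(v)$ corresponds to $\pP^{\vee,0-}(v^\vee)$. For the same reason, these loci are invariant under both fiberwise actions. Hence $\Psi$ descends to the DT categories.

It remains to compare the conditions on the passive factors. By adjunction, they say that an object is right orthogonal to certain Hall products on $\fB$. Exterior products split-generate the category of a product of QCA stacks~\cite[Corollary~4.2.3]{DG13}. So the conditions amount to right orthogonality to the objects $B\boxtimes A$, where $B$ runs through a fixed subset of $\Coh(\fB)$ and $A$ is arbitrary. By the construction of $\Psi$ we have $\Psi(B\boxtimes A)\cong B\boxtimes\Psi(A)$, so the conditions correspond. We finish by applying Theorem~\ref{thm:wcf} for $W^\vee$ at $t=0$.
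\end{proof}

\subsection{The generating series}
Introduce symbols $s(v,w)$ for the factors $\b{S}(v)_w$ with $d(v)>0$, and $\ell(v)$ for the factors $\DT(\pP^{0+}(v))$. Do the same for $W^\vee$, using the same symbols if $W\cong W^\vee$. Put $\ell(v)=0$ if $\pP^0(v)=\emptyset$, and identify the symbols related by Proposition~\ref{prop:symmetry}.

Let $\Lambda$ be the polynomial ring over $\mathbb{Q}$ on the resulting symbols. Each monomial with exactly one factor $\ell$ determines a category up to equivalence. By Proposition~\ref{prop:symmetry} and Lemma~\ref{lem:bounded}, only finitely many such monomials have a given total curve class.

\begin{thm}\label{thm:rational}
Let $\cC_1,\ldots,\cC_N$ be the categories of the monomials of total class $\beta$. Let $m_j(n)$ and $m_j^\vee(n)$ be the multiplicities of the $j$-th monomial in Corollary~\ref{cor:all}, for $W$ and for $W^\vee$. Then
\[
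R_j(q)=\sum_nm_j(n)q^n,\qquad R_j^\vee(q)=\sum_nm^\vee_j(n)q^n
\]
are expansions of rational functions whose poles in $\mathbb{C}^*$ are roots of unity. They satisfy $R_j^\vee(q)=R_j(1/q)$.
\end{thm}
\begin{proof}
For rational $t$ and $\nu$, define $a(v,w)\in\Lambda$ by
\[
\log\Bigl(1+\sum s(v,w)q^ny^\beta\Bigr)=\sum a(v,w)q^ny^\beta .
\]
Both sums run over the $v=(\beta,n)$ and $w$ with $\mu(v)=t$ and $w=\nu d(v)$. Each replacement in Proposition~\ref{prop:symmetry}~(i)--(iii) is linear in $(v,w)$ and permutes these index sets. So the elements $a(v,w)$ have the same symmetries as the $s(v,w)$.

Let $\mathsf N_{n,\beta}$ be the mean value of the periodic function $w\mapsto a(v,w)$. Then
\[
\mathsf N_{n+H\cdot\beta,\beta}=\mathsf N_{n,\beta}=\mathsf N^\vee_{-n,\beta},\qquad
\sum_{0\le w<\chi(v)}a(v,w)=\chi(v)\,\mathsf N_{n,\beta}\quad\text{for }\chi(v)>0 .
\]
The last identity holds because $\chi(v)$ is a period.

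Let $\mathsf P_{n,\beta}\in\Lambda$ be the sum of the monomials of the components in Corollary~\ref{cor:all}. That corollary now reads
\begin{align}\label{eq:product}
\sum_{n,\beta}\mathsf P_{n,\beta}q^ny^\beta=\prod_{\beta>0,\ \chi(\beta,n)>0}\exp\bigl(\chi(\beta,n)\mathsf N_{n,\beta}q^ny^\beta\bigr)\sum_{n,\beta}\ell(\beta,n)q^ny^\beta .
\end{align}
For fixed $\beta$, the last sum is a Laurent polynomial in $q$ by Lemma~\ref{lem:bounded}. The substitution $q\mapsto1/q$ takes it to its analogue for $W^\vee$.

The function $c(n)=\chi(\beta,n)\mathsf N_{n,\beta}$ is affine-linear on each residue class modulo $H\cdot\beta$. So $\sum_{\chi(\beta,n)>0}c(n)q^n$ is a Laurent polynomial divided by $(1-q^{H\cdot\beta})^2$. Expanding it at $q=\infty$ gives the identity of rational functions
\[
\sum_{\chi(\beta,n)>0}c(n)q^n=-\sum_{\chi(\beta,n)<0}c(n)q^n=\sum_{\chi^\vee(\beta,n)>0}\chi^\vee(\beta,n)\mathsf N^\vee_{n,\beta}q^{-n}.
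\]
The coefficient of $y^\beta$ in (\ref{eq:product}) is a polynomial in these rational functions and Laurent polynomials. The theorem follows by taking the coefficient of the $j$-th monomial.
\end{proof}

\end{document}
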